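\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{A Hurwitz bound in terms of gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex curve on which a finite nonabelian simple group $G$ acts faithfully has gonality at least $c\,|G|^{1-\varepsilon}$, where $c>0$ depends only on $\varepsilon>0$. Nothing is assumed about the quotient curve or the branch points, and the statement is false for $\varepsilon=0$. More precisely, for any finite group of automorphisms of a curve of gonality $d$, we bound the product of the orders of its large nonabelian composition factors by a constant times $d^{1+\varepsilon}$. We do so by extending the action from the curve to a variety of bounded dimension and small volume, called an \emph{envelope}, which is cut out by the equations of low degree satisfied by the translates of a pencil. To analyze the action on the envelope we use two recent results: the existence of good minimal models, and volume comparison for singular Ricci-flat K\"ahler metrics. Without them the same proof gives the exponent $2/3-\varepsilon$, where the classical exponent is $1/2$.
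\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The purpose of this paper is to bound the order of a finite simple group of automorphisms of a complex curve in terms of the gonality of the curve, with the best possible exponent and with no condition on the quotient. We obtain the bound by regarding the curve as an invariant subvariety of a variety of bounded dimension, on which the group acts birationally.

The \emph{gonality} $\gon(C)$ of a smooth projective connected curve $C$ is the least degree of a nonconstant map $C\to\PP^1$. If $C$ has genus $p\geq 2$, then $\gon(C)\leq(p+3)/2$, and a group $G$ acting faithfully on $C$ has order at most $84(p-1)$, by Hurwitz. For arbitrary groups the genus cannot be traded for the gonality, since all cyclic groups act on $\PP^1$. So let $G$ be nonabelian and simple. If $C/G$ is rational, then $\gon(C)\leq|G|$. How much smaller than $|G|$ can the gonality be?

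Two methods have been used to bound it from below. The first applies the Castelnuovo--Severi inequality to a minimal pencil and its translates, and then the theorem of Hurwitz; see \cite{Po} for arguments of this kind. It works for every curve, but it only shows that $\gon(C)$ is at least a constant times $|G|^{1/2}$.

The second is spectral. Zograf \cite{Zo} and Abramovich \cite{Ab} combined the inequality of Li and Yau \cite{LY} with Selberg's eigenvalue bound, and found that the gonality of a congruence modular curve grows linearly with the index. Ellenberg, Hall and Kowalski replaced Selberg's bound with the expansion of Cayley--Schreier graphs. For a family of covers of a \emph{fixed} curve, branched over a \emph{fixed} set, whose graphs expand at least logarithmically, they proved that the gonality is linear in the degree up to a power of the logarithm; see \cite{EHK}, Thm.~8. Together with the diameter bound of Breuillard and Tointon \cite{BT}, their argument gives the exponent $1-\varepsilon$ for all simple Galois groups. However, its constant comes from comparing the Laplacian of a Riemann surface with that of a graph, and depends on the punctured base. Control is lost when the base degenerates, or when its genus or the number of punctures grows. As far as we know, no exponent above $1/2$ was available for all curves. Is the dependence on the base really there?

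We prove that it is not. For a finite group $G$ and a real number $c$, let $|G|_c$ be the product of the orders of the nonabelian composition factors of $G$ of order greater than $c$, counted with multiplicity. Our Theorem~\ref{main} says that for each $\varepsilon>0$ there is a constant $c$ such that
\begin{equation}\label{intro}
|G|_c\leq c\,\gon(C)^{1+\varepsilon}
\end{equation}
for every finite group $G$ and every complex curve $C$ on which it acts faithfully. In particular, $\gon(C)\geq c^{-1}|G|^{1-\varepsilon}$ if $G$ is nonabelian and simple. The alternating groups show that $\varepsilon$ cannot be removed. It follows that each cover of curves whose monodromy group is simple of Lie type and of bounded rank has gonality almost linear in its degree, whatever the base; see Proposition~\ref{covers}. We also obtain bounds for level structures on abelian schemes that do not depend on the family, and a form of Hilbert irreducibility for points of large degree; see Propositions~\ref{level}~and~\ref{hilbert}.

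Here is how the proof goes. Let $\varphi$ be a function of degree $d$ on $C$. Each subset $A\subseteq G$ gives a map from $C$ to affine space, whose coordinates are the translates of $\varphi$ by $A$. Fix an integer $n$, and consider the equations of degree slightly above $d^{1/n}$ satisfied by the image. We choose $A$ so that further translates have little effect on the Hilbert function. Then the equations single out a variety of dimension at most $n$ containing the image of $C$, its envelope. The envelopes of the various $A$ project onto one another, and this makes $G$ act on a common function field. The outcome is Theorem~\ref{extension}: the group $G$ acts birationally and faithfully on a variety $Z$ of dimension $j\leq n$, carrying a big base-point-free divisor $L$ with
\[
K_Z\cdot L^{j-1}\leq L^j\leq d^{1+1/n+\varepsilon}.
\]
We then break $Z$ up by fibrations whose fibers are rationally connected or of Kodaira dimension zero, until we reach a point or a variety of general type. Large simple groups cannot occur in the action on the fibers. On the last base the group is bounded by the volume, by the theorem of Hacon, McKernan and Xu \cite{HMX}, and the volume is bounded by a multiple of $L^j$.

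Several of these steps have antecedents. That a curve with small Hilbert function should lie on a larger variety of small degree is the guiding principle of Castelnuovo theory; see \cite{EGH}. Playing the upper bound of Chardin \cite{Ch} against the lower bound of Chardin and Philippon \cite{CP} is a technique from diophantine geometry, used for instance by Amoroso and Viada \cite{AV}. The extremal choice of $A$ is of a kind common in additive combinatorics, as in \cite{Pe}. The alternation of the two types of fibrations is due to Campana \cite{Ca}.

The second half of the proof rests on two results of 2026 that are so far available as preprints, and which we quote without reproving: the existence of good minimal models \cite{OA}, and the theorem of Guo, Song and Sturm \cite{GSS} on singular Ricci-flat metrics. They are stated as Theorems~\ref{good}~and~\ref{rcd}. We keep track of their use, as the exponent $1+1/n+\varepsilon$ in \eqref{intro} requires them only in dimension at most $n$. For $n=2$ they are classical, and for $n=3$ they are found in \cite{Ka} and \cite{FGS}. Thus the lower bounds $|G|^{2/3-\varepsilon}$ and $|G|^{3/4-\varepsilon}$ for the gonality, as well as Theorem~\ref{extension}, are independent of \cite{OA} and \cite{GSS}.

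Some questions are left open. First, our constants are not explicit. Can $|G|^{\varepsilon}$ be replaced by a power of $\log|G|$, or by a constant for groups of Lie type of bounded rank? Second, \eqref{intro} ignores the small composition factors. Does it hold with the index of the solvable radical on the left?

The paper is arranged in the following way. Section~\ref{hf} collects the estimates for Hilbert functions. In Section~\ref{env} we construct the envelopes, and in Section~\ref{ext} we extend the action to them. In Section~\ref{fibers} we bound the composition factors of groups acting on the two types of fibers. The main theorem is proved in Section~\ref{bound} and applied to covers in Section~\ref{cov}. Section~\ref{exa} contains examples.

\section{Hilbert functions}\label{hf}

We work over $\C$. Varieties are irreducible. Unless embedded in an affine space, curves are smooth, projective and connected.

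Given a closed subset $W\subseteq\A^k$, we denote by $H_W(m)$ the dimension of the space of functions on $W$ induced by polynomials of degree at most $m$. If $W$ has pure dimension, $\deg W$ is the degree of its closure in $\PP^k$.

\begin{theorem}[Chardin; Chardin--Philippon]\label{cp}
Let $W\subseteq\A^k$ be a nonempty closed subset of pure dimension $j$. Then:
\begin{enumerate}
\item For each $m\geq1$,
\[
\binom{m+j}{j}\leq H_W(m)\leq\deg W\binom{m+j}{j}.
\]
\item If $W$ is a union of irreducible components of the common zero set of a collection of polynomials of degree at most $\delta$, where $\delta\geq 1$, then for each $m>k\delta$,
\[
H_W(m)\geq\deg W\binom{m-k\delta+j}{j}.
\]
\end{enumerate}
\end{theorem}

The lower bound in (1) holds because $j$ of the coordinates are algebraically independent on $W$. The upper bound is proved in \cite{Ch}. Statement (2) is \cite{CP}, Cor.~3, applied to the closure of $W$. There it appears with $(k-j)(\delta-1)$ in place of the larger number $k\delta$; see also \cite{AV}.

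\begin{lemma}\label{proj}
Let $Z\subseteq\A^k$ be a closed subvariety and $Y$ the closure of its image under a linear projection. Then $\deg Y\leq\deg Z$. If $Z\to Y$ is generically finite of degree $e$, then $e\deg Y\leq\deg Z$.
\end{lemma}

\begin{proof}
A general affine subspace of codimension $\dim Y$ meets $Y$ in $\deg Y$ general points. Its inverse image is an affine subspace whose intersection with $Z$ has at least $\deg Y$ irreducible components, and at least $e\deg Y$ in the generically finite case. By B\'ezout's inequality, \cite{Fu}, Ex.~12.3.1, it has at most $\deg Z$ of them.
\end{proof}

\begin{proposition}\label{canonical}
Let $W\subseteq\A^k$ be an irreducible component, of dimension $j\geq1$, of the common zero set of a collection of polynomials of degree at most $\delta$, where $\delta\geq1$. Let $Z$ be a resolution of the closure of $W$ in $\PP^k$, and $H$ the pullback of a hyperplane. Then
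\[
K_Z\cdot H^{j-1}\leq 2k\delta\deg W.
\]
\end{proposition}

\begin{proof}
Put $w:=\deg W$. Let $\Gamma$ be the intersection of $W$ with $j-1$ general hyperplanes. By Bertini's theorem, $\Gamma$ is an irreducible curve of degree $w$, and the same hyperplanes cut out on $Z$ a smooth curve birational to $\Gamma$. Let $p$ be its genus. Riemann--Roch gives $H_\Gamma(m)\leq mw+1-p$ for large $m$.

Since the hyperplanes are general, $\Gamma$ lies in no other component of the given zero set. So it is a component of the zero set obtained by adding their equations. Hence $H_\Gamma(m)\geq w(m-k\delta+1)$ for large $m$, by Theorem~\ref{cp}(2). It follows that $p-1\leq k\delta w$. By adjunction, $K_Z\cdot H^{j-1}=2p-2-(j-1)w\leq 2k\delta w$.
\end{proof}

\section{Envelopes}\label{env}

In this section and the next we fix an integer $n\geq1$ and a real number $\varepsilon>0$. Let $G$ be a finite group acting on a curve $C$, and $\varphi$ a nonconstant rational function on $C$ of degree at most $d$. We always assume that $d$ is sufficiently large in terms of $n$ and $\varepsilon$. The symbols $O(\cdot)$, $o(1)$ and $\sim$ refer to $d\to\infty$, and are uniform in $C$, $G$, $\varphi$ and all the subsets of $G$ under consideration.

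For each $g\in G$ put $x_g:=g\cdot\varphi\in\C(C)$, so that $g\cdot x_h=x_{gh}$. For each nonempty $A\subseteq G$, let $\A^A$ be the affine space with coordinates $X_a$ for $a\in A$. Let $C_A\subseteq\A^A$ be the closure of the image of $C$ under $(x_a\,|\,a\in A)$, and put $h_A:=H_{C_A}$. Clearly, $h_A\leq h_B$ if $A\subseteq B$. Renaming each $X_a$ as $X_{ga}$ identifies $C_A$ with $C_{gA}$, so $h_{gA}=h_A$. Also, the polynomials of degree at most $m$ in the $x_a$ have poles bounded by $m$ times the sum of the polar divisors of the $x_a$. Thus
\begin{equation}\label{rr}
h_A(m)\leq m|A|d+1\leq 2m|A|d\quad\text{for each }m\geq 1.
\end{equation}

We will look at $h_A$ only in finitely many degrees. Put
\[
\nu:=n(4n+4),\qquad T:=\lceil d^{\varepsilon/(2\nu+2)}\rceil,\qquad
m_i:=\lceil d^{1/n}\rceil\,T^i\quad\text{for }i=1,\dots,\nu.
\]

\begin{definition}
A nonempty subset $A\subseteq G$ is called \emph{small} if $|A|\leq\sqrt T$. For each $i=1,\dots,\nu$, let $V_i(A)\subseteq\A^A$ be the common zero set of the polynomials of degree at most $m_i$ that vanish on $C_A$. Let $j_i(A)$ be the largest dimension of an irreducible component of $V_i(A)$ containing $C_A$.
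\end{definition}

The sets $V_i(A)$ decrease with $i$, hence $j_1(A)\geq\cdots\geq j_\nu(A)\geq 1$. Furthermore, for each closed subset $W$,
\begin{equation}\label{same}
C_A\subseteq W\subseteq V_i(A)\quad\Longrightarrow\quad H_W(m)=h_A(m)\text{ for each }m\leq m_i.
\end{equation}

\begin{lemma}\label{dim}
If $A$ is small, then $j_1(A)\leq n$.
\end{lemma}

\begin{proof}
Otherwise, Theorem~\ref{cp}(1), \eqref{same} and \eqref{rr} would give
\[
\frac{m_1^{n+1}}{(n+1)!}\leq h_A(m_1)\leq 2m_1\sqrt T\,d.
\]
Since $m_1^n\geq dT^n$, this is impossible for large $d$.
\end{proof}

\begin{lemma}\label{stable}
Let $A$ be small, and suppose $j_a(A)=j_b(A)=j$ for certain $a<b$. Then there is a unique $j$-dimensional closed subvariety $Y$ with $C_A\subseteq Y\subseteq V_b(A)$. Furthermore, $Y$ is an irreducible component of $V_a(A)$, and
\[
h_A(m_i)\sim\frac{m_i^j}{j!}\deg Y\quad\text{for }a<i\leq b.
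\]
\end{lemma}

\begin{proof}
Such subvarieties exist by the definition of $j_b(A)$. Each of them lies in a component of $V_a(A)$ that contains $C_A$, and is equal to that component because $j_a(A)=j$. So they are finite in number. Let $W$ be their union, and $Y$ one of them of least degree.

Let $a<i\leq b$. Then $|A|m_a\leq m_i/\sqrt T$. Apply Theorem~\ref{cp}(2) to $W$, with $\delta=m_a$, and Theorem~\ref{cp}(1) to $Y$. Using \eqref{same}, and that $j\leq n$, we get
\[
(1-o(1))\frac{m_i^j}{j!}\deg W\leq H_W(m_i)=h_A(m_i)=H_Y(m_i)\leq(1+o(1))\frac{m_i^j}{j!}\deg Y.
\]
If $W\neq Y$ then $\deg W\geq2\deg Y$, which is impossible for large $d$. So $W=Y$, and the asymptotic formula follows.
\end{proof}

The range of indices in which $j_i(A)$ is constant depends on $A$. In order to compare different subsets we need a common range. Put $\beta:=\sqrt{\log d}$, and fix a nonempty subset $A_0\subseteq G$ at which the function
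\[
\Phi(A):=|A|^{-\beta}\prod_{i=1}^{\nu}h_A(m_i)
\]
attains its maximum.

\begin{definition}
A subset $A\subseteq G$ is called \emph{admissible} if it contains $gA_0$ for some $g\in G$ and $|A|\leq(\log d)^2|A_0|$.
\end{definition}

Put $\kappa:=(\log d)^{2\beta}$. Notice that $\kappa=d^{o(1)}$, whereas $T$ is at least a fixed positive power of $d$.

\begin{lemma}\label{extremal}
Each admissible $A$ is small, and satisfies
\[
h_{A_0}(m_i)\leq h_A(m_i)\leq\kappa\,h_{A_0}(m_i)\quad\text{for }i=1,\dots,\nu.
\]
\end{lemma}

\begin{proof}
Since $\Phi(A_0)\geq\Phi(\{1\})\geq1$, it follows from \eqref{rr} that $|A_0|^\beta\leq(2m_\nu|A_0|d)^\nu$. Thus $(\beta-\nu)\log|A_0|=O(\log d)$, whence $|A_0|=d^{o(1)}$. So admissible sets are small.

If $A$ is admissible, then each ratio $h_A(m_i)/h_{A_0}(m_i)$ is at least $1$, because $A$ contains a translate of $A_0$. As $\Phi(A)\leq\Phi(A_0)$, the product of these ratios is at most $(|A|/|A_0|)^\beta\leq\kappa$.
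\end{proof}

\begin{proposition}\label{common}
There are integers $s$ and $j$, with $1\leq s<\nu$ and $1\leq j\leq n$, such that $j_s(A)=j_{s+1}(A)=j$ for every admissible $A$.
\end{proposition}

\begin{proof}
By Lemma~\ref{dim}, the nonincreasing sequence $j_i(A_0)$ takes at most $n$ values. Hence it has a constant value $j$ on a set $I$ of $4n+4$ consecutive indices. Split $I$ into a lower block of $2n+1$ indices, two middle indices $s$ and $s+1$, and an upper block of $2n+1$ indices.

Let $A$ be admissible, and consider either block. Again by Lemma~\ref{dim}, the block contains three consecutive indices $a$, $a+1$, $a+2$ at which $j_i(A)$ has the same value, say $j'$. Lemma~\ref{stable}, applied to $A$ and to $A_0$ with $b=a+2$, yields
\[
\frac{h_A(m_{a+2})}{h_A(m_{a+1})}\sim T^{j'}\qquad\text{and}\qquad
\frac{h_{A_0}(m_{a+2})}{h_{A_0}(m_{a+1})}\sim T^{j}.
\]
By Lemma~\ref{extremal}, the two fractions differ by a factor between $\kappa^{-1}$ and $\kappa$. Since $\kappa=o(T)$, we have $j'=j$. So $j_i(A)=j$ for an index $i<s$ and for an index $i>s+1$, and hence for $s$ and $s+1$.
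\end{proof}

Fix $s$ and $j$ as in Proposition~\ref{common}, and put $N:=m_{s+1}$.

\begin{definition}
Let $A$ be admissible. The \emph{envelope} of $C_A$ is the unique $j$-dimensional closed subvariety $Z_A$ such that $C_A\subseteq Z_A\subseteq V_{s+1}(A)$.
\end{definition}

It is well defined by Lemma~\ref{stable}, which also tells us that $Z_A$ is a component of $V_s(A)$ and that
\begin{equation}\label{degree}
h_A(N)\sim\frac{N^j}{j!}\deg Z_A.
\end{equation}

\begin{proposition}\label{compatible}
Let $A$ and $B$ be admissible, and put $v:=\deg Z_{A_0}$. Then:
\begin{enumerate}
\item $\deg Z_A\leq2\kappa v$.
\item For each $g\in G$, renaming the $X_a$ as $X_{ga}$ identifies $Z_A$ with $Z_{gA}$.
\item If $A\subseteq B$, then the projection $\A^B\to\A^A$ restricts to a dominant, generically finite map $Z_B\to Z_A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Statement (1) follows from \eqref{degree} and Lemma~\ref{extremal}. Statement (2) follows from the uniqueness of the envelope.

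As for (3), let $Y$ be the closure of the image of $Z_B$. It is irreducible and contains $C_A$. It lies in $V_{s+1}(A)$, because each equation of $C_A$ is one of $C_B$. Also, $\deg Y\leq2\kappa v$ by (1) and Lemma~\ref{proj}. If $\dim Y<j$, then \eqref{degree}, \eqref{same} and Theorem~\ref{cp}(1) give
\[
(1-o(1))\frac{N^j}{j!}\,v\leq h_{A_0}(N)\leq h_A(N)=H_Y(N)\leq2\kappa v\binom{N+j-1}{j-1}.
\]
This implies $N=O(\kappa)$, which is false for large $d$. Thus $\dim Y=j$, and so $Y=Z_A$.
\end{proof}

\section{Extending the action}\label{ext}

\begin{theorem}\label{extension}
For each integer $n\geq1$ and each $\varepsilon>0$ there is $d_0$ with the following property. Let $G$ be a finite group acting faithfully on a curve $C$, and suppose $\C(C)$ is generated by the translates of a function $\varphi$ of degree at most $d$, where $d\geq d_0$. Then $G$ acts faithfully by birational maps on a smooth projective variety $Z$ of dimension $j$, with $1\leq j\leq n$, which carries a big base-point-free divisor $L$ such that
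\[
K_Z\cdot L^{j-1}\leq L^j\leq d^{1+1/n+\varepsilon}.
\]
\end{theorem}

We do not claim that the class of $L$ is invariant.

\begin{proof}
Keep the notation of Section~\ref{env}. We proceed in three steps.

\medskip
\noindent{\bf Step 1.} There is a set $A_1\supseteq A_0$ with $|A_1|\leq|A_0|+\log d$ such that $Z_{A_1\cup\{g\}}\to Z_{A_1}$ is birational for every $g\in G$.
\smallskip

Start with $A=A_0$. As long as there is $g$ for which $Z_{A\cup\{g\}}\to Z_A$ is not birational, add it to $A$. By Lemma~\ref{proj}, each addition at least doubles $\deg Z_A$. By Proposition~\ref{compatible}(1), at most $\log_2(2\kappa)$ additions can be made while the sets remain admissible. Since $\log_2(2\kappa)=o(\log d)$, they do remain admissible, and the process stops at a set $A_1$ as required.

\medskip
\noindent{\bf Step 2.} The group $G$ acts faithfully on the field $E:=\C(Z_{A_1})$.
\smallskip

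For each $g\in G$, let $y_g\in E$ be the function that corresponds to the coordinate $X_g$ under the birational map $Z_{A_1\cup\{g\}}\to Z_{A_1}$. Let $B$ be any set containing $A_1$ with $|B|\leq2|A_1|+2$. It is admissible. The projection $Z_B\to Z_{A_1}$ embeds $E$ in $\C(Z_B)$, and it factors through $Z_{A_1\cup\{b\}}$ for each $b\in B$. Hence $X_b=y_b$ in $\C(Z_B)$. As the coordinates generate this field, $\C(Z_B)=E$.

Given $g,h\in G$, put $B:=A_1\cup g^{-1}A_1\cup\{h\}$. What we have just said applies to both $B$ and $gB$. By Proposition~\ref{compatible}(2), there is thus a $\C$-automorphism $\sigma_g$ of $E$ such that $\sigma_g(y_b)=y_{gb}$ for each $b\in B$. The $y_b$ for $b\in A_1$ generate $E$, so $\sigma_g$ does not depend on $h$. Therefore $\sigma_g(y_h)=y_{gh}$ for all $g,h\in G$, and $g\mapsto\sigma_g$ is an action.

Suppose $\sigma_g$ is the identity. For each $h\in G$ put $B:=A_1\cup\{h,gh\}$. Then $X_{gh}-X_h$ vanishes on $Z_B$, hence on $C_B$. So $g$ fixes $x_h$. Since the $x_h$ generate $\C(C)$, we have $g=1$.

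\medskip
\noindent{\bf Step 3.} A smooth projective model of $E$ carries a divisor $L$ as in the statement.
\smallskip

Let $Z$ be a resolution of the projective closure of $Z_{A_1}$. Let $H$ be the pullback of a hyperplane, and put $L:=NH$. Since $Z_{A_1}$ is a component of $V_s(A_1)$ and $A_1$ is small, Proposition~\ref{canonical} gives
\[
K_Z\cdot H^{j-1}\leq2\sqrt T\,m_sH^j\leq NH^j.
\]
Thus $K_Z\cdot L^{j-1}\leq L^j$. Finally, by \eqref{degree} and \eqref{rr},
\[
L^j=N^j\deg Z_{A_1}\leq2\,n!\,h_{A_1}(N)\leq4\,n!\,\lceil d^{1/n}\rceil T^{\nu+1}d=O(d^{1+1/n+\varepsilon/2}).
\]
For large $d$ this is at most $d^{1+1/n+\varepsilon}$.
\end{proof}

\section{Groups acting on the fibers}\label{fibers}

\begin{definition}
A metric space is called \emph{$D$-doubling} if each finite subset $O$ of diameter $r>0$ is covered by at most $D$ closed balls of radius $r/5$ centered at points of $O$.
\end{definition}

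The next lemma uses a trace to bound the multiplicity of an eigenvalue, as Sarnak and Xue do in \cite{SX}. See \cite{BFT} for related results on finite homogeneous metric spaces.

\begin{lemma}\label{doubling}
For each $D$ there is $c$ such that, if a finite group acts faithfully by isometries on a $D$-doubling metric space, then each of its nonabelian composition factors has order at most $c$.
\end{lemma}

\begin{proof}
Let $S$ be such a factor. Choose a subgroup $\Gamma$ of least order admitting a surjection onto $S$. By minimality, and since $S$ is simple, each proper normal subgroup of $\Gamma$ has trivial image in $S$. So each nontrivial quotient of $\Gamma$ surjects onto $S$.

We claim that $\Gamma$ has a nontrivial complex representation of dimension at most $D^2$. Indeed, let $O$ be an orbit of $\Gamma$ of diameter $r>0$. The closed balls of radius $r/5$ in $O$ all have the same number $b$ of points, and $|O|\leq Db$. Let $P$ be the operator on $\C^O$ that averages over these balls. It is symmetric, fixes the constants and commutes with $\Gamma$. Furthermore,
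\[
\tr P^2=|O|/b\leq D.
\]
On the other hand, $O$ contains two disjoint closed balls of radius $2r/5$, so each ball of that radius has at most $|O|/2$ points. Each row of $P^2$ is a probability vector supported on such a ball, hence the sum of the squares of its entries is at least $2/|O|$. Summing over the rows, $\tr P^4\geq2$.

Let $\lambda_1,\lambda_2,\dots$ be the eigenvalues of $P$ on the orthogonal complement of the constants, with multiplicity. We have shown that $\sum\lambda_i^2\leq D$ and $\sum\lambda_i^4\geq1$. Thus $\lambda_i^2\geq1/D$ for some $i$, and the corresponding eigenspace has dimension at most $D^2$. It is stable under $\Gamma$, and contains no nonzero invariant vector because $\Gamma$ is transitive on $O$. This proves the claim.

By Jordan's theorem, the image of $\Gamma$ in this representation has an abelian normal subgroup of index bounded in terms of $D$. The image surjects onto $S$, and that subgroup maps trivially. So $|S|$ is at most the index.
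\end{proof}

We now state the two recent results we use.

\begin{theorem}\label{good}
Each smooth projective variety that is not uniruled is birational to a projective $\mathbb Q$-factorial terminal variety with semiample canonical divisor.
\end{theorem}

This is classical for curves and surfaces. For threefolds see \cite{KM} and \cite{Ka}. In general, the canonical divisor of such a variety is pseudoeffective by \cite{BDPP}. Nonvanishing for smooth varieties and abundance for nef log canonical divisors are proved in all dimensions in \cite{OA}; see also \cite{LA}. Nonvanishing for smooth varieties implies the existence of minimal models by \cite{Ha}.

Let $F$ be a normal projective variety with canonical singularities and $K_F\sim_{\mathbb Q}0$. By \cite{EGZ}, each ample class on $F$ contains a unique Ricci-flat K\"ahler current with bounded potentials. It is a smooth metric on the regular locus $F_{\rm reg}$.

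\begin{theorem}\label{rcd}
The completion of $F_{\rm reg}$ with respect to such a metric, endowed with the Riemannian measure, is a compact noncollapsed $\mathrm{RCD}(-1,2\dim F)$ space.
\end{theorem}

This is a special case of \cite{GSS}, Thm.~1.1. For threefolds it is in \cite{FGS}, and for smooth $F$ it is classical. We need only one consequence, the Bishop--Gromov inequality; see \cite{St}. These metrics are used to study fundamental groups in \cite{FGSW}.

\begin{proposition}\label{fiberbound}
For each $n$ there is $c$ with the following property. Let $F$ be a smooth projective variety of dimension at most $n$ which is rationally connected or has Kodaira dimension zero. Then the nonabelian composition factors of each finite group $G$ of birational automorphisms of $F$ have order at most $c$.
\end{proposition}

\begin{proof}
If $F$ is rationally connected, then $G$ has an abelian normal subgroup of index bounded in terms of $n$. This is the theorem of Prokhorov and Shramov \cite{PS}, whose hypothesis on the boundedness of Fano varieties was proved by Birkar \cite{Bi}.

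Assume $F$ has Kodaira dimension zero. By Theorem~\ref{good}, it has a projective $\mathbb Q$-factorial terminal model $F_0$ with $K_{F_0}\sim_{\mathbb Q}0$. We claim that there is a model $F_1$ with canonical singularities and $K_{F_1}\sim_{\mathbb Q}0$ on which $G$ acts by automorphisms. If $\dim F\leq2$ we take $F_1:=F_0$, which is smooth.

In general, $G$ acts on $F_0$ by isomorphisms in codimension one; see \cite{KM}, Cor.~3.54. Let $\Delta$ be the sum of the translates of an effective ample divisor. It is big and invariant, so $G$ acts on the graded ring $R:=\bigoplus_m H^0(F_0,m\Delta)$. For small rational $t>0$ the pair $(F_0,t\Delta)$ is klt, and $K_{F_0}+t\Delta\sim_{\mathbb Q}t\Delta$. By \cite{BCHM}, the ring $R$ is finitely generated and $F_0\dashrightarrow F_1:=\operatorname{Proj}R$ is a birational contraction. A pluricanonical form with neither zeros nor poles on $F_0$ has none on $F_1$, and is regular on every smooth model. Thus $K_{F_1}\sim_{\mathbb Q}0$ and $F_1$ has canonical singularities, as claimed.

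Choose a $G$-invariant ample class on $F_1$. Its Ricci-flat metric is invariant, by uniqueness. So $G$ acts faithfully by isometries on the completion $M$ of the regular locus. Since $M$ is compact by Theorem~\ref{rcd}, we may assume that its diameter is at most $1$, after multiplying the class by a small rational number. Theorem~\ref{rcd} applies to the rescaled metric as well. By the Bishop--Gromov inequality there is thus $D$, depending only on $n$, such that
\[
\vol B(x,3r)\leq D\vol B(x,r/10)\quad\text{for each }x\in M\text{ and }0<r\leq1.
\]

Let $O\subseteq M$ be finite of diameter $r>0$. Choose a maximal subset $\{x_1,\dots,x_q\}\subseteq O$ of points at mutual distances greater than $r/5$. The balls $B(x_i,r/10)$ are disjoint and their union is contained in each $B(x_i,3r)$. Considering the one of least volume, we get $q\leq D$. By maximality, the closed balls of radius $r/5$ around the $x_i$ cover $O$. So $M$ is $D$-doubling, and Lemma~\ref{doubling} applies.
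\end{proof}

\section{The gonality bound}\label{bound}

\begin{lemma}\label{volume}
Let $Z$ be a smooth projective variety of dimension $j$, and $L$ a big base-point-free divisor with $K_Z\cdot L^{j-1}\leq L^j$. Let $Z\dashrightarrow B$ be a dominant rational map to a smooth projective variety of general type and positive dimension. Then $\vol(K_B)\leq j^jL^j$.
\end{lemma}

\begin{proof}
Pulling $L$ back to a smooth modification of $Z$ changes neither $L^j$ nor $K_Z\cdot L^{j-1}$. So we may assume the map is a morphism. Put $b:=\dim B$, and let $Y$ be the intersection of $j-b$ general members of $|L|$. By Bertini's theorem, $Y$ is smooth and irreducible of dimension $b$. Since $L$ is big on the general fiber, $Y$ dominates $B$. Hence $K_Y$ is big and $\vol(K_B)\leq\vol(K_Y)$.

Now, $(L|_Y)^b=L^j$ and, by adjunction,
\[
K_Y\cdot(L|_Y)^{b-1}=(K_Z+(j-b)L)\cdot L^{j-1}\leq jL^j.
\]
The Khovanskii--Teissier inequality and Fujita approximation, \cite{La}, Thms.~1.6.1 and 11.4.4, yield
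\[
\vol(K_Y)\,\big((L|_Y)^b\big)^{b-1}\leq\big(K_Y\cdot(L|_Y)^{b-1}\big)^b.
\]
Thus $\vol(K_Y)\leq j^bL^j$.
\end{proof}

Recall that $|G|_c$ is the product of the orders of the nonabelian composition factors of $G$ of order greater than $c$. It does not increase with $c$, and $|G|_c=|K|_c\,|G/K|_c$ for each normal subgroup $K\subseteq G$.

\begin{proposition}\label{leveln}
For each integer $n\geq1$ and each $\varepsilon>0$ there is $c$ such that
\[
|G|_c\leq c\,\gon(C)^{1+1/n+\varepsilon}
\]
for every finite group $G$ acting faithfully on a curve $C$.
\end{proposition}

The proof uses Theorems~\ref{good} and \ref{rcd} only in dimension at most $n$, and the latter only for smooth varieties if $n\leq2$.

\begin{proof}
Put $\theta:=1+1/n+\varepsilon$. We will show that $|G|_c\leq c\,(\deg\varphi)^\theta$ for each nonconstant rational function $\varphi$ on $C$.

Assume first that the translates of $\varphi$ generate $\C(C)$. Apply Theorem~\ref{extension} with $d:=\max\{d_0,\deg\varphi\}$ to obtain $Z$ and $L$. We define a sequence of dominant maps of smooth projective varieties,
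\[
Z=Z_0\dashrightarrow Z_1\dashrightarrow\cdots\dashrightarrow Z_t,
\]
as follows. If $Z_i$ is a point or of general type, we stop. If $Z_i$ is uniruled, the next map is its maximal rationally connected fibration; see \cite{Ko}, IV.5. Otherwise $Z_i$ has nonnegative Kodaira dimension by Theorem~\ref{good}, and the next map is its Iitaka fibration. The dimension drops each time, so the sequence is finite.

Both fibrations depend only on the function field. Thus each $\C(Z_i)$ is a $G$-stable subfield of $\C(Z)$. Let $G_i$ be the kernel of the action on it, so that $1=G_0\subseteq G_1\subseteq\cdots\subseteq G_t$. By equivariant resolution, we may choose the models so that $G$ acts by automorphisms and all the maps are morphisms. Then $G_{i+1}/G_i$ preserves the fibers of $Z_i\to Z_{i+1}$, and acts faithfully on a very general one. That fiber is rationally connected or has Kodaira dimension zero. By Proposition~\ref{fiberbound}, there is $c_1$ depending only on $n$ such that $|G_t|_{c_1}=1$. Hence
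\[
|G|_{c_1}\leq|G/G_t|.
\]

If $Z_t$ is a point, then $G/G_t$ is trivial. Otherwise $G/G_t$ is a group of birational automorphisms of a variety of general type of dimension at most $n$. By \cite{HMX}, Thm.~1.1, its order is at most $c_2\vol(K_{Z_t})$, where $c_2$ depends only on $n$. By Lemma~\ref{volume},
\[
|G/G_t|\leq c_2n^nL^j\leq c_2n^nd^\theta\leq c_2n^nd_0^\theta(\deg\varphi)^\theta.
\]
This gives the required constant $c$ in the case at hand.

In general, the translates of $\varphi$ generate the function field of a curve $C'$, and $G$ acts on $C'$. Let $e$ be the degree of $C\to C'$, and $K$ the kernel of the action. Then $|K|\leq e$, and $\varphi$ has degree $(\deg\varphi)/e$ on $C'$. Applying the first case to $G/K$ and $C'$, we obtain
\[
|G|_c\leq|K|\,|G/K|_c\leq e\,c\Big(\frac{\deg\varphi}{e}\Big)^\theta\leq c\,(\deg\varphi)^\theta.\qedhere
\]
\end{proof}

\begin{theorem}\label{main}
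For each $\varepsilon>0$ there is $c\geq1$ such that
\[
|G|_c\leq c\,\gon(C)^{1+\varepsilon}
\]
for every finite group $G$ acting faithfully on a curve $C$. If $G$ is nonabelian and simple, then
\[
\gon(C)\geq c^{-1}|G|^{1-\varepsilon}.
\]
\end{theorem}

\begin{proof}
The first statement is Proposition~\ref{leveln}, applied with $\varepsilon/2$ and an integer $n\geq2/\varepsilon$. The second is trivial if $|G|\leq c$. Otherwise $|G|_c=|G|$, and so
\[
\gon(C)\geq(|G|/c)^{1/(1+\varepsilon)}\geq c^{-1}|G|^{1-\varepsilon}.\qedhere
\]
\end{proof}

\section{Covers}\label{cov}

Let $Y\to X$ be a cover of curves of degree $m$, with monodromy group $G$ and Galois closure $C$. The map $C\to Y$ has degree $|G|/m$. Composing it with a minimal pencil on $Y$ we get
\begin{equation}\label{down}
\gon(Y)\geq\frac{m}{|G|}\gon(C).
\end{equation}

\begin{proposition}\label{covers}
Let $Y\to X$ be a cover of curves of degree $m$ whose monodromy group $G$ is nonabelian and simple. Let $\varepsilon>0$. Then:
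\begin{enumerate}
\item $\gon(Y)\geq a\,m\,|G|^{-\varepsilon}$, where $a>0$ depends only on $\varepsilon$.
\item If $G$ is of Lie type and of rank at most $r$, then $\gon(Y)\geq a'm^{1-\varepsilon}$, where $a'>0$ depends only on $r$ and $\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Statement (1) follows from \eqref{down} and Theorem~\ref{main}. In the situation of (2), the lower bounds in \cite{LS} for the degrees of the representations of $G$ give $|G|\leq m^b$, where $b$ depends only on $r$. Apply (1) with $\varepsilon/b$.
\end{proof}

\begin{proposition}\label{level}
For each $r\geq1$ and $\varepsilon>0$ there is $a>0$ with the following property. Consider a principally polarized abelian scheme of relative dimension $r$ over a dense open subset of any curve, and a prime $\ell$ such that the monodromy on the $\ell$-torsion is $\mathrm{Sp}_{2r}(\FF_\ell)$. Let $C$ and $Y$ be the completions of the covers parameterizing, respectively, the symplectic bases and the nonzero points of the $\ell$-torsion. Then
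\[
\gon(C)\geq a\,\ell^{\,r(2r+1)-\varepsilon}\qquad\text{and}\qquad\gon(Y)\geq a\,\ell^{\,2r-\varepsilon}.
\]
\end{proposition}

\begin{proof}
By decreasing $a$ we may assume $\ell$ is large. The group $G:=\mathrm{Sp}_{2r}(\FF_\ell)$ acts faithfully on $C$. Its order is asymptotic to $\ell^{\,r(2r+1)}$, and it has a nonabelian composition factor of order $|G|/2$. So the first inequality follows from Theorem~\ref{main}. The second follows from the first and \eqref{down}, since the cover $Y$ has degree $\ell^{2r}-1$.
\end{proof}

Over a rational base the gonalities are at most the degrees of the covers, so both exponents are sharp. For $r=1$ and a versal family of elliptic curves, we get back the bound of Zograf and Abramovich at prime level, up to the factor $\ell^{-\varepsilon}$, with no appeal to Selberg's theorem.

Our last statement concerns fibers over algebraic points. See \cite{EHK} and \cite{KN} for other results that derive irreducibility from gonality.

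\begin{proposition}\label{hilbert}
For each $\varepsilon>0$ there is $a>0$ with the following property. Let $C\to X$ be a Galois cover of geometrically connected curves over a number field, with nonabelian simple group $G$. Let $\mu$ be the least index of a proper subgroup of $G$. Then only finitely many closed points of $X$ of degree less than $a\,\mu\,|G|^{-\varepsilon}$ have reducible fiber.
\end{proposition}

\begin{proof}
If an unramified closed point has reducible fiber, its decomposition group is a proper subgroup $\Gamma\subset G$, and it lifts to a closed point of $C/\Gamma$ of the same degree. By the theorem of Faltings and Frey \cite{Fr}, a curve of gonality greater than $2e$ has finitely many points of degree at most $e$. Apply Proposition~\ref{covers}(1) to each of the finitely many curves $C/\Gamma$, and halve the constant.
\end{proof}

\section{Examples}\label{exa}

\begin{example}
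Theorem~\ref{main} fails for $\varepsilon=0$. Indeed, let $m\geq5$ be odd. The $3$-cycles
\[
(1\ 2\ 3),\quad(3\ 4\ 5),\quad\dots,\quad(m-2\ \ m-1\ \ m)
\]
generate the alternating group $G$ on $m$ letters, and their product is an $m$-cycle. Together with the inverse of the product, they are the branch cycles of a cover $Y\to\PP^1$ of degree $m$. Its total ramification is $2(m-1)$, so $Y$ is rational. By \eqref{down}, the Galois closure $C$ satisfies $\gon(C)\leq|G|/m$.
\end{example}

\begin{example}
The envelope may be larger than the curve. Let $C$ be the Fermat curve $x^d+y^d=1$, with the action of $G:=\mu_d\times\mu_d$, and let $\varphi:=x+y$. Take $n=2$ and $\varepsilon=1/2$. The translates of $\varphi$ are linear forms in $x$ and $y$. Those indexed by $A_0$ are not all proportional, as otherwise one more translate would raise $h_{A_0}(m_1)$ from $m_1+1$ to $\binom{m_1+2}{2}$, against Lemma~\ref{extremal}. So, for each admissible $A$, the curve $C_A$ has degree $d$ and spans a plane. Since $m_\nu<d$ for large $d$, each $V_i(A)$ is that plane. Thus we may take $Z=\PP^2$, with $G$ acting diagonally. Here $|G|=d^2$ while $\gon(C)=d-1$, which agrees with Theorem~\ref{main} because $G$ is abelian.
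\end{example}

\begin{example}
No bound of this kind holds in characteristic $p>0$. For each power $q\geq4$ of $p$, the simple group $\mathrm{PSL}_2(\FF_q)$ acts faithfully on $\PP^1$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ab} D.~Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), no.~20, 1005--1011.

\bibitem{AV} F.~Amoroso and E.~Viada, \emph{Small points on subvarieties of a torus}, Duke Math. J. 150 (2009), 407--442.

\bibitem{BFT} I.~Benjamini, H.~Finucane and R.~Tessera, \emph{On the scaling limit of finite vertex transitive graphs with large diameter}, Combinatorica 37 (2017), 333--374.

\bibitem{Bi} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021), 347--405.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

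\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

\bibitem{BT} E.~Breuillard and M.~Tointon, \emph{Nilprogressions and groups with moderate growth}, Adv. Math. 289 (2016), 1008--1055.

\bibitem{Ca} F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004), 499--630.

\bibitem{Ch} M.~Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989), 305--318.

\bibitem{CP} M.~Chardin and P.~Philippon, \emph{R\'egularit\'e et interpolation}, J. Algebraic Geom. 8 (1999), 471--481; erratum, 11 (2002), 599--600.

\bibitem{EGH} D.~Eisenbud, M.~Green and J.~Harris, \emph{Higher Castelnuovo theory}, Ast\'erisque 218 (1993), 187--202.

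\bibitem{EHK} J.~Ellenberg, C.~Hall and E.~Kowalski, \emph{Expander graphs, gonality, and variation of Galois representations}, Duke Math. J. 161 (2012), 1233--1275.

\bibitem{EGZ} P.~Eyssidieux, V.~Guedj and A.~Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009), 607--639.

\bibitem{Fr} G.~Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. 85 (1994), 79--83.

\bibitem{FGS} X.~Fu, B.~Guo and J.~Song, \emph{RCD structures on singular K\"ahler spaces of complex dimension three}, arXiv:2503.08865.

\bibitem{FGSW} X.~Fu, B.~Guo, J.~Song and J.~Wang, \emph{Fundamental groups of Calabi--Yau spaces}, arXiv:2610.09269.

\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{GSS} B.~Guo, J.~Song and J.~Sturm, \emph{Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.

\bibitem{HMX} C.~Hacon, J.~McKernan and C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013), 1077--1111.

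\bibitem{Ha} K.~Hashizume, \emph{On the non-vanishing conjecture and existence of log minimal models}, Publ. Res. Inst. Math. Sci. 54 (2018), 89--104.

\bibitem{KN} B.~Kadets and D.~Neftin, \emph{Hilbert irreducibility for algebraic points}, arXiv:2606.10584.

\bibitem{Ka} Y.~Kawamata, \emph{Abundance theorem for minimal threefolds}, Invent. Math. 108 (1992), 229--246.

\bibitem{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{LS} V.~Landazuri and G.~Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974), 418--443.

\bibitem{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{LY} P.~Li and S.-T.~Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. 69 (1982), 269--291.

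\bibitem{LA} \emph{Log abundance via pluricanonical nonvanishing}, preprint, arXiv:2612.25116.

\bibitem{OA} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 24 September 2026, \url{https://github.com/openai/math}.

\bibitem{Pe} G.~Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica 32 (2012), 721--733.

\bibitem{Po} B.~Poonen, \emph{Gonality of modular curves in characteristic $p$}, Math. Res. Lett. 14 (2007), 691--701.

\bibitem{PS} Yu.~Prokhorov and C.~Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. 138 (2016), 403--418.

\bibitem{SX} P.~Sarnak and X.~Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991), 207--227.

\bibitem{St} K.-T.~Sturm, \emph{On the geometry of metric measure spaces. II}, Acta Math. 196 (2006), 133--177.

\bibitem{Zo} P.~Zograf, \emph{Small eigenvalues of automorphic Laplacians in spaces of parabolic forms}, J. Soviet Math. 36 (1987), 106--114.

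\end{thebibliography}

\end{document}
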